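# Global well-posedness of the attractive plasma–charge system in three dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the three-dimensional Vlasov–Poisson system coupled to finitely many moving point charges that attract the plasma. We prove global existence and uniqueness with no smallness or symmetry assumption. The plasma may overlap the charges. For $C^1$ data that are compactly supported away from the charges, the solution is classical off the charges for all time, including along trajectories that have collided with a charge. The same results hold for a self-gravitating gas around a moving point mass.

## 1. Introduction

Let $K(y)=y/|y|^3$ on $\mathbb R^3$, let $q_j,m_j>0$ for $1\le j\le N$, and let $\gamma=\pm1$. We study

$$
\begin{gathered}
\partial_tf+v\cdot\nabla_xf+\Big(\gamma E-\sum_jq_jK(x-\xi_j)\Big)\cdot\nabla_vf=0,\qquad E=K*\rho,\quad \rho=\int f\,dv,\\
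\dot\xi_j=\eta_j,\qquad m_j\dot\eta_j=-q_jE(t,\xi_j)+\gamma\sum_{i\ne j}q_iq_jK(\xi_j-\xi_i).
\end{gathered}\tag{1.1}
$$

For $\gamma=1$ this describes electrons and point ions. For $\gamma=-1$ and $m_j=q_j$ it describes a gravitating gas and point masses. In both cases the point particles, which we call charges, attract the gas.

### Previous results

Without charges, the global theory is due to Pfaffelmoser, Schaeffer, and Lions–Perthame [10, 11, 8]. For *repulsive* charges, global well-posedness was proved by Caprino–Marchioro [2] in two dimensions and by Marchioro–Miot–Pulvirenti [9] in three. See [5, 13] for weak solutions overlapping a repulsive charge.

In the *attractive* case, particles can reach a charge with infinite speed, and much less is known.

- In two dimensions, Caprino, Marchioro, Miot and Pulvirenti [3] proved global existence, without uniqueness, when the energy of a particle relative to the charges is bounded on the initial support.
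- In three dimensions, Chen, Zhang and Wei [4] constructed global weak solutions.
- Kepka and Widmayer [6] obtained unique global solutions for small, radial data supported on hyperbolic orbits around a point mass at rest.

According to [6], strong well-posedness in the attractive case "is not known (not even locally in time)". Wu [14] describes the global existence of classical solutions in three dimensions as "totally open". We solve both problems.

### The result

Let $r=r(t,x)=\min_j|x-\xi_j(t)|$. With $j$ the first index attaining the minimum, put

$$h(t,x,v)=\tfrac12|v-\eta_j(t)|^2-q_j/r .$$

Call $(f,\xi,\eta)$ an **admissible solution** on $[0,T]$ if:

- $f\ge0$ is bounded in $L^1\cap L^\infty(\mathbb R^6)$ and narrowly continuous in time;
- the $\xi_j(t)$ are distinct, and $\xi_j,\eta_j$ are absolutely continuous;
- $|h|$ is bounded on $\{f>0\}$;
- (1.1) holds in the sense of distributions.

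The first three conditions give $\rho\lesssim1+r^{-1/2}$, by (2.2) below. Hence all terms in (1.1) make sense.

**Theorem.** *Let $\gamma=1$ and $N\ge1$, or let $\gamma=-1$ and $N=1$. Let the $\xi_j(0)$ be distinct and the $\eta_j(0)$ arbitrary. Let $0\le f_0\in L^1\cap L^\infty$, with $|h(0,\cdot)|$ bounded on $\{f_0>0\}$.*

**(a) Global existence.** *There is a solution on $[0,\infty)$ that is admissible on every $[0,T]$. It satisfies*
$$|h|\le Ce^{Ct}\ \text{ on }\{f>0\},\qquad \rho\le Ce^{Ct}(1+r^{-1/2}).$$

**(b) Uniqueness.** *On each $[0,T]$ it is the only admissible solution with these data. Almost every characteristic avoids the charges, and $f$ is transported by the resulting measure-preserving flow.*

**(c) Classical solutions.** *Suppose that $f_0\in C^1_c$ vanishes for $x$ near the points $\xi_j(0)$. Then $\xi_j\in C^2$. On the set $\{r>0\}$, the function $f$ is $C^1$ in $(t,x,v)$ and $\nabla_xE$ is continuous.*

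The hypothesis is the three-dimensional analogue of the one in [3]. It covers all bounded, compactly supported data vanishing near the charges, as well as data overlapping them. The proofs of (b) and (c) apply to every admissible solution, for any $\gamma$ and $N$. We do not treat two-dimensional uniqueness, or uniqueness among all finite-energy weak solutions.

### Method

For (a) we use the relative energy of [2, 3, 9] and time averaging along trajectories as in [10, 11]. Coulomb deflections are handled by an inequality involving only the total variation of the relative velocity of two particles. Identities along pairs of characteristics also appear in [15].

The main difficulty is (b). The force gradient is of size $r^{-3}$, which is integrable neither against $\rho$ nor along a collision orbit, so the usual stability estimate [7] does not apply. Near a charge we compare trajectories through their Kepler elements, a classical device of celestial mechanics [12]. The accelerations of a charge in two solutions cannot be compared well enough pointwise. We compare their time integrals instead, using the momentum balance of the nearby plasma. A close passage then costs only a logarithmic amplification. We absorb it because each particle makes at most one close passage in a short time.

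We write $A\lesssim B$ for $A\le CB$, and $A\approx B$ for a two-sided bound. We fix a smooth cutoff $0\le\chi\le1$ with $\chi=1$ on $B_1$ and support in $B_2$.

## 2. Global existence

### 2.1. The relative energy

Put $U(y)=(|y|^2+\varepsilon^2)^{-1/2}$ and $K_\varepsilon=-\nabla U$. In this section $K$ is replaced by $K_\varepsilon$ throughout (1.1). In §2.1 we allow $\varepsilon=0$. We assume that the $\eta_j$ are bounded and that $|\xi_i-\xi_j|\ge8d$ for $i\neq j$, where $0<d\le1$.

Let $(X,V)$ be a characteristic. When $r\le d$, we drop the index $j$ of the nearest charge and set $Y=X-\xi$, $W=V-\eta$. Then

$$
\dot W=-qK_\varepsilon(Y)+F(t,Y),\qquad F(t,y)=\gamma E(t,\xi+y)-\dot\eta-\sum_{i\ne j}q_iK_\varepsilon(y+\xi-\xi_i),\tag{2.1}
$$

and $|F|\lesssim1+\|E\|_\infty$. Define

$$\omega=\sum_j\chi\Big(\frac{x-\xi_j}{d}\Big)\eta_j,\qquad \tilde h=\tfrac12|v-\omega|^2-\sum_jq_jU(x-\xi_j).$$

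For $\varepsilon=0$ we have $1+|\tilde h|\approx1+|h|$. For $Q\ge1$, the condition $|\tilde h|\le Q^2$ confines $v$ to a ball or a spherical shell, and gives

$$|v|\lesssim Q+r^{-1/2},\qquad \big|\{v:|\tilde h|\le Q^2\}\big|\lesssim Q^3+Q^2r^{-1/2}.\tag{2.2}$$

Along a characteristic,

$$\frac{d\tilde h}{dt}=(V-\omega)\cdot\Big(\gamma E-\frac{d}{dt}\omega(t,X)\Big)+\sum_jq_jK_\varepsilon(X-\xi_j)\cdot(\omega-\eta_j).$$

The last sum is bounded, and $\nabla\omega=0$ for $r\le d$. Hence, while $|\tilde h|\le Q^2$,

$$\Big|\frac{d\tilde h}{dt}\Big|\lesssim(1+|V|)\Big(Q+|E(X)|+\sum_j|E(\xi_j)|\Big).\tag{2.3}$$

Since $y\cdot K_\varepsilon(y)\le U(y)$, we also have, for $r\le d$,

$$\frac{d^2}{dt^2}\frac{r^2}2=\frac d{dt}(Y\cdot W)\ge\tfrac12|W|^2+\tilde h-r|F|.\tag{2.4}$$

**Lemma 1.** *Let $Q$ be large. If $|\tilde h|\le Q^2$ and $\|E\|_\infty\le Q^2$ on an interval $J$ with $|J|\le Q^{-3}$, then $\int_J|V|\,dt\lesssim Q^{-2}$.*

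*Proof.* While $r\ge Q^{-2}$, we have $|V|+|\dot r|\lesssim Q$. So the claim is immediate unless $r\lesssim Q^{-2}$ on all of $J$. In that case $|Y\cdot W|\lesssim Q^{-1}$, and (2.4) gives $\int_J|W|^2\lesssim Q^{-1}$. Apply Cauchy–Schwarz. ∎

We will use two elementary bounds, in which $B$ is any ball of radius $s$:

$$\int_B\frac{r(x')^{-1/2}}{|x-x'|^2}\,dx'\lesssim s^{1/2},\qquad \big\||\cdot|^{-2}*\varphi\big\|_\infty\lesssim\|\varphi\|_{5/3}^{5/9}\|\varphi\|_\infty^{4/9}.\tag{2.5}$$

### 2.2. Approximate solutions

For small $\varepsilon>0$, take the datum $f_0^\varepsilon=f_0\mathbf 1_{r>\varepsilon^{2/3}}$. It has bounded velocity support. The kernel $K_\varepsilon$ is bounded and Lipschitz, so Picard iteration gives a global solution transported by a measure-preserving flow. This solution conserves

$$\mathcal K+\frac\gamma2\int\rho\,U*\rho-\sum_jq_j\,U*\rho(\xi_j)+\gamma\sum_{i<j}q_iq_jU(\xi_i-\xi_j),$$

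where $\mathcal K=\frac12\int|v|^2f+\frac12\sum m_j|\eta_j|^2$. By (2.2), the initial energy is bounded uniformly in $\varepsilon$.

The standard interpolation inequalities give $\|U*\rho\|_\infty\lesssim\|\rho\|_{5/3}^{5/6}\lesssim\mathcal K^{1/2}$. The last term of the energy is nonnegative or absent. Therefore, uniformly in $t$ and small $\varepsilon$,

$$\mathcal K+\|\rho\|_{5/3}\le C,\qquad|\xi_i-\xi_j|\ge8d\quad(i\ne j)\tag{2.6}$$

for some $d>0$. Also $0\le|y|^{-1}-U(y)\le\varepsilon^2|y|^{-3}$, so $\tilde h(0,\cdot)$ is uniformly bounded on $\{f_0^\varepsilon>0\}$.

**Proposition 2.** *Uniformly in $\varepsilon$, we have $|\tilde h|\le Ce^{Ct}$ on $\{f>0\}$.*

*Proof.* Consider a time interval of length $T'$, to be fixed below. Let $Q^2$ be the larger of a large constant $Q_*^2$ and the supremum of $|\tilde h|$ on $\{f>0\}$ over this interval. It is finite because $\varepsilon>0$. Splitting $\rho$ at $r=Q^{-2}$ and using (2.2) and (2.5) gives $\|E\|_\infty\lesssim Q^{4/3}$.

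Divide the interval into pieces of length between $c/(2Q)$ and $c/Q$, with $c$ a small constant. Fix one piece $I$. By Lemma 1 and (2.3), for every particle,

$$\operatorname{osc}_I(X-\xi_j)\le d/2,\qquad\operatorname{osc}_I\tilde h\lesssim Q^{4/3}.\tag{2.7}$$

Set

$$e(t,x)=\int\frac{\rho(t,x')\,dx'}{|x-x'|^2+Q^{-4}},\qquad G(t)=Q+\sum_je(t,\xi_j(t)),\qquad\mathcal A=1+\int_IG\,dt.$$

By (2.2) and (2.5), $|\cdot|^{-2}*\rho\lesssim Q+e$. The Hardy–Littlewood–Sobolev inequality gives $\int\rho|E|\lesssim\|\rho\|_{3/2}^2\lesssim1$. Labelling particles by their initial point $z$, we conclude that

$$\int\Big(\sup_I|V|+\int_I|\dot V|\,dt\Big)f_0^\varepsilon\,dz\lesssim\mathcal A.\tag{2.8}$$

**Step 1: the field along a curve.** Let $\zeta$ be a curve on an interval $J\subset I$, with $\sup|\dot\zeta|+\int_J|\ddot\zeta|\lesssim Q$. We claim that

$$\int_Je(t,\zeta(t))\,dt\lesssim\sqrt{\mathcal A}.\tag{2.9}$$

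Call a particle *fast* if $\sup_I\tilde h>Q^{3/2}$. By (2.6) and (2.7), the fast particles have mass $O(Q^{-3/2})$.

The other particles have density at most $\min(\rho,CQ^{9/4})+Cr^{-3/2}$. Each of these two terms contributes $O(Q)$ to $e$, the first by (2.5) and the second by scaling. Particles with $r\le Q^{-2}$ also contribute $O(Q)$. Since $Q|J|\lesssim1$, it remains to treat fast particles at times when $|V-\dot\zeta|\lesssim Q$.

Write $P=X-\zeta$. For each component and each $b>0$,

$$\frac d{dt}\Big(\dot P_i\arctan\frac{P_i}b\Big)=\frac{b\dot P_i^2}{P_i^2+b^2}+\ddot P_i\arctan\frac{P_i}b .$$

Consequently

$$\int_J\frac{|\dot P|^2}{|P|^2+b^2}\,dt\lesssim\frac1b\Big(\sup_J|\dot P|+\int_J|\ddot P|\,dt\Big).$$

By (2.8) and the mass bound, the integral of the right side over the fast particles is $O(\mathcal A/b)$.

Consider the contribution to (2.9) from $p\le|\dot P|<2p$. Use the bound on $\|f\|_\infty$ where $|P|<b$, and the last inequality where $|P|\ge b$. The contribution is at most

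$$C\Big(\frac{p^3b}Q+\frac{\mathcal A}{p^2b}\Big).$$

Optimizing in $b$ gives $C\sqrt{p\mathcal A/Q}$. Summing over $p\in2^{\mathbb Z}$ with $p\lesssim Q$ proves (2.9).

The curves $\xi_j$ satisfy the hypothesis of (2.9). Thus $\mathcal A\lesssim\sqrt{\mathcal A}$, and so $\mathcal A\lesssim1$.

**Step 2: particles of extreme energy.** Suppose a particle has $|\tilde h|\ge Q^2/2$ somewhere on $I$. By (2.7), $|\tilde h|\ge Q^2/4$ on all of $I$. We claim that

$$\int_I|d\tilde h/dt|\,dt\lesssim Q.\tag{2.10}$$

For every particle with $r\le d$, (2.2) gives $|Y||W|\lesssim Q^3(|Y|^2+Q^{-4})$. Differentiating $e(t,\xi_j(t))$ in Lagrangian variables, and using (2.6) for particles farther than $d$ from $\xi_j$, we get $|\dot G|\lesssim Q^3G$. So $G$ varies by a bounded factor on intervals of length $Q^{-3}$. Lemma 1 yields

$$\int_I(1+|V|)G\,dt\lesssim Q\int_IG\,dt\lesssim Q.$$

This controls all terms of (2.3) except the one containing $E(X)$. It also controls that term while $r\lesssim Q^{-2}$, since then $|E(X)|\lesssim G$. If $\tilde h\le-Q^2/4$, then $r\lesssim Q^{-2}$ throughout $I$, and (2.10) follows.

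Now let $\tilde h\ge Q^2/4$. By (2.7), either $r\ge d/2$ on $I$ or $r\le d$ on $I$. In the second case (2.4) gives $(r^2)''\gtrsim Q^2$. Hence $r\gtrsim Q|t-t_0|$, where $t_0$ minimizes $r$ on $I$.

In both cases $\{r>Q^{-2}\}$ consists of at most two intervals. On each of them, $|V|\lesssim Q$ and
$$\int|\dot V|\,dt\lesssim\int(Q^{4/3}+r^{-2})\,dt\lesssim Q.$$
So (2.9) applies with $\zeta=X$, and gives $\int(1+|V|)|E(X)|\,dt\lesssim Q$ there. This proves (2.10).

**Step 3: iteration.** There are $O(T'Q)$ pieces. If $H_0$ bounds $|\tilde h|$ at the start of the interval, then throughout the interval

$$|\tilde h|\le\max(H_0,Q^2/2)+CT'Q^2 .$$

Fix $T'$ with $CT'\le1/4$. Then $Q^2\le\max(Q_*^2,2H_0)$. Iterating proves the proposition. ∎

### 2.3. Proof of (a)

On $[0,T]$, Proposition 2 and (2.2) give $\rho_\varepsilon\le C_T(1+r_\varepsilon^{-1/2})$. Hence $\rho_\varepsilon$ is bounded in $L^1\cap L^5$, the functions $E_\varepsilon$ and $\dot\eta_j^\varepsilon$ are bounded, and $\int(|\dot X|+|\dot V|)f_0^\varepsilon\,dz\le C_T$.

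The measures $f_\varepsilon(t)$ are therefore tight and narrowly equicontinuous in time. Along a subsequence, $f_\varepsilon(t)\to f(t)$ narrowly for every $t$, and $\xi_j^\varepsilon\to\xi_j$ in $C^1_{\rm loc}$. Truncating the kernel and using the $L^5$ bound shows that $E_\varepsilon(t)\to K*\rho(t)$ locally uniformly.

The forces of the charges converge locally uniformly off the charges. Near the charges, $\int_{r_\varepsilon<s}\rho_\varepsilon r_\varepsilon^{-2}\le C_Ts^{1/2}$. We may thus pass to the limit in (1.1). The $L^\infty$ bound, the separation (2.6), and the support bound of Proposition 2 pass to the limit too. This proves (a). ∎

## 3. The structure of admissible solutions

From now on $\varepsilon=0$, and we consider an arbitrary admissible solution on $[0,T]$. Constants may depend on $T$, on the bounds for $f$, $h$ and $\eta$, and on $d$.

Since $\rho\lesssim1+r^{-1/2}$, the field $E$ is bounded and continuous, so $\xi_j\in C^2$. Off the charges, $E$ is locally log-Lipschitz in $x$. Characteristics are therefore unique until they reach a charge, and their local flow preserves Lebesgue measure.

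**Lemma 3.**

1. *Along a characteristic, $1+|h|$ varies by at most a constant factor.*
2. *Fix $H$ and a time. The states with $|h|\le H$ whose characteristic comes within a small distance $s$ of a charge during $[0,T]$ form a set of measure $O(s)$.*
3. *Almost every characteristic is collision-free on $[0,T]$, and $f$ is transported by the flow.*

*Proof.* (1) Suppose $|\tilde h|\le Q^2$ on an interval of length $T'$, with $Q$ large. Then (2.3) and Lemma 1 give $\operatorname{osc}\tilde h\lesssim T'Q^2+1$. Choose $T'$ small and iterate, as in Step 3 above.

(2) By (2.2), the set $\{r\le2s,\ |h|\le C\}$ has volume $O(s^{5/2})$. A characteristic going from $r=2s$ to $r=s$ spends time $\gtrsim s^{3/2}$ in it. Use Fubini's theorem and preservation of measure.

(3) The first assertion follows from (2). For the second, we use the superposition principle [1, Theorem 8.2.1]. It states that a narrowly continuous family of probability measures solving a continuity equation, with a vector field in $L^p$ of the solution for some $p>1$, is the family of time marginals of a measure on integral curves. Here $p=6/5$ works, because $\int\rho\,r^{-12/5}\lesssim1$. Almost every such curve starts at a point whose characteristic is collision-free. By local uniqueness it equals that characteristic. ∎

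### 3.1. The force near a charge

For small $s$, split $E(t,\xi(t)+y)=E^{<s}(t,y)+E^{>s}(t,y)$, where

$$E^{<s}(t,y)=\int K(y-y')\chi(y'/s)\rho(t,\xi(t)+y')\,dy'.$$

For $|y|\le s/2$,

$$|E^{<s}|\lesssim s^{1/2},\qquad|\nabla_yE^{>s}|\lesssim s^{-1/2},\qquad|\partial_tE^{>s}|\lesssim s^{-1}.\tag{3.1}$$

The first two bounds follow from the density bound. The third follows from the continuity equation in the frame of the charge: the flux $\int(v-\eta)f\,dv$ is integrable, and is $O(1/r)$ near the charge. Taking $s=2R$ gives

$$|F(t,y)-F(t',0)|\lesssim R^{1/2}\qquad\text{if }|y|\le R,\quad|t-t'|\lesssim R^{3/2}.\tag{3.2}$$

### 3.2. Close passages

Fix $H$. An *$H$-characteristic* is a collision-free characteristic on $[0,T]$ along which $|h|\le H$. We take $H$ large enough that $f_0$-almost every characteristic is one.

Choose $r_0\le d$ so small that $Hr_0\le q_j/4$ for all $j$, and that, for $r\le r_0$,

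$$\frac d{dt}(Y\cdot W)=2h+\frac qr+Y\cdot F\ge\frac q{2r}.$$

On an interval where $r\le r_0$, the function $r^2$ is strictly convex. Let $t_0$ be its minimum point. Integrating from $t_0$ and using $|Y\cdot W|\lesssim r^{1/2}$ gives

$$|t-t_0|\lesssim r(t)^{3/2},\qquad\text{hence}\qquad\int_Jr^{-1/2}dt\lesssim|J|^{2/3}\tag{3.3}$$

for every subinterval $J$.

Going from $r_0/2$ to $r_0$ takes a time bounded below. So there is $T_0>0$ with the following property: *within any time interval of length $T_0$, the set $\{r\le s\}$ is an interval or empty, for every $s\le r_0/2$.*

### 3.3. Kepler elements

For relative coordinates $(y,w)$, write $r=|y|$ and $h=|w|^2/2-q/r$. On $\Omega=\{r>0,\ r|h|\le q/4\}$, define

$$L=y\times w,\qquad A=w\times L-q\frac yr,\qquad\sigma=y\cdot w,\qquad \tau=\int_0^\sigma\frac{|L|^2+s^2}{S(s)(q+S(s))}\,ds,$$

where $S(s)=\big(q^2+2h(|L|^2+s^2)\big)^{1/2}$.

The identity $|L|^2+\sigma^2=2qr+2hr^2$ gives $S(\sigma)=q+2hr$. Hence $q/2\le S\le3q/2$ on the range of integration. It follows that $\tau$ is smooth and

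$$r=\frac{|L|^2+\sigma^2}{q+S(\sigma)}\approx|L|^2+|\tau|^{2/3},\qquad\partial_\sigma\tau=\frac r{S(\sigma)}>0.\tag{3.4}$$

The unperturbed Kepler flow conserves $h,A,L$. It has $\dot\sigma=S(\sigma)/r$, and therefore $\dot\tau=1$.

We index these functions by their degree of homogeneity under $(y,w)\mapsto(cy,c^{-1/2}w)$:

$$Z=(Z_{-1},Z_0,Z_{1/2},Z_{3/2})=(h,A,L,\tau).$$

The derivative $B_k=\partial_wZ_k$ has degree $k+\frac12$. Along (2.1),

$$\dot Z_k=\mathbf 1_{k=3/2}+B_kF,\qquad|B_k|\lesssim r^{k+1/2},\qquad|\dot B_k|\lesssim r^{k-1}.\tag{3.5}$$

Below, $\delta$ denotes an unbarred quantity minus the corresponding barred one. We set $r^+=\max(r,\bar r)$ and $r^-=\min(r,\bar r)$.

**Lemma 4.** *For any two points of $\Omega$,*

$$|\delta y|+(r^-)^{3/2}|\delta w|\le C\sum_k(r^+)^{1-k}|\delta Z_k|.\tag{3.6}$$

*If $r^+\le2r^-$ and $\varphi$ is smooth on $\Omega$ and homogeneous of degree $k$, then*

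$$|\delta\varphi|\le Cr^{k-1}\big(|\delta y|+r^{3/2}|\delta w|\big).\tag{3.7}$$

*Proof.* By scaling, assume $r^+=1$. The sets $\Omega\cap\{c\le r\le1\}$ are compact, which gives (3.7).

If $r^-\le c$ with $c$ small, then (3.4) gives $|\delta L|+|\delta\tau|\gtrsim1$. The left side of (3.6) is bounded, so (3.6) holds in this case.

For $r^-\ge c$, it suffices to show that $Z$ is an injective immersion, since such a map is bi-Lipschitz on compact sets. By (3.4), $(h,L,\tau)$ determines $\sigma$ and $r$ smoothly. Moreover $|A|^2=q^2+2h|L|^2\ge q^2/4$, and

$$|A|^2y=(|L|^2-qr)A+\sigma\,L\times A,\qquad|A|^2rw=-q\sigma A+S(\sigma)\,L\times A.$$

For $L\ne0$, these identities follow by taking scalar products with $A$ and $L\times A$. They extend to $L=0$ by continuity. They provide a smooth left inverse of $Z$. ∎

Finally, let $\psi_j=\chi(2(x-\xi_j)/r_0)$. For states with $|h|\le H$, define

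$$\mathcal Z_t(x,v)=\Big(x,\ \big(1-\textstyle\sum_j\psi_j\big)v,\ \big(\psi_jZ(x-\xi_j,v-\eta_j)\big)_{j\le N}\Big),$$

using $q=q_j$ in the $j$-th entry. By Lemma 4, on $\{r\ge s\}$ the map $\mathcal Z_t$ is bi-Lipschitz, with constants polynomial in $1/s$. By (3.3) and (3.5), it is uniformly $\frac23$-Hölder in time along $H$-characteristics.

## 4. Uniqueness

Consider two admissible solutions with the same initial data, and mark the second by bars. Given a large $\Lambda$, a **close pair** consists of $H$-characteristics $z=(X,V)$ and $\bar z=(\bar X,\bar V)$ of the two solutions such that

$$|\mathcal Z_0(z(0))-\mathcal Z_0(\bar z(0))|\le e^{-2\Lambda}.$$

In particular, for $f_0$-almost every initial point, the two characteristics starting there form a close pair.

**Proposition 5.** *There are $T_1,\Lambda_0>0$, depending only on $H$ and the bounds of the two solutions, such that for $\Lambda\ge\Lambda_0$, every close pair, and $t\le T_1$,*

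$$|\mathcal Z_t(z(t))-\bar{\mathcal Z}_t(\bar z(t))|+\sum_j|\delta\xi_j(t)|\le e^{-\Lambda/4}.$$

*Proof.* We will choose constants $M,\Gamma\ge1$, and then take $\Lambda$ large. **In this proof, $C,C_1,C_2$ are independent of $M,\Gamma,\Lambda$. The constants in $\lesssim$, $\approx$ and $O(\cdot)$ may depend on $M$ and $\Gamma$, but not on $\Lambda$.** Set

$$a=\Lambda^{-2/3},\qquad\beta=\Lambda^{7/6},\qquad\theta(t)=e^{-\Lambda+M\Lambda t},\qquad\ell=\theta^{2/3},\qquad T_1=\min\Big(T,T_0,\frac1{2M}\Big).$$

Then $e^{-\Lambda}\le\theta\le e^{-\Lambda/2}$ on $[0,T_1]$. Define

$$\langle s\rangle=\min(a,\max(s,\ell)),\qquad g(s)=\langle s\rangle^{-1}+\beta,\qquad D(s)=\langle s\rangle^{1/2}g(s).$$

Note that $a^{-1/2}\le D\le g$ and $g(a)\le2\beta$. On time intervals of length $O(1/\Lambda)$, all these functions vary by bounded factors. On such intervals we omit their time argument.

For a close pair, let $r$ and $\bar r$ be the distances to the charges of the respective solutions. Put

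$$u=|\delta X|+\min(a,r^-)^{3/2}|\delta V|,\qquad u_c=\sum_j\big(|\delta\xi_j|+a^{3/2}|\delta\eta_j|\big).$$

We assume that on $[0,t_*]\subset[0,T_1]$,

$$u\le\Gamma\theta D(r^-)\ \text{ for all close pairs},\qquad u_c\le\theta a^{-1/2},\tag{4.1}$$

and we improve both bounds by a factor of two.

By (4.1), $|r-\bar r|\le(\Gamma+1)\theta D(r^-)$. Also $\theta D(s)/\langle s\rangle\le(\ell/\langle s\rangle)^{3/2}+\beta\ell$. Hence there is $\kappa=\kappa(\Gamma)\ge2$ such that

$$r^+\le2r^-\quad\text{or}\quad r^+\le\kappa\ell.\tag{4.2}$$

In particular $\langle r\rangle\approx\langle\bar r\rangle$.

**Step 1: the difference of the fields.** Let $(x,\bar x)$ be the positions of a close pair, or let $(x,\bar x)=(\xi_j,\bar\xi_j)$, in which case $r=0$. We claim that

$$|E(t,x)-\bar E(t,\bar x)|\lesssim\Lambda\theta g(r).\tag{4.3}$$

Write both fields as integrals against $f_0$. Use the bound
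$$|K(y)-K(\bar y)|\lesssim\min\big(m^{-2},|y-\bar y|m^{-3}\big),\qquad m=\min(|y|,|\bar y|).$$
By (4.1) and (4.2), it suffices to estimate

$$\int\rho(x')\min\Big(\frac1{|x-x'|^2},\frac{\theta\,(D(r)+D(r'))}{|x-x'|^3}\Big)dx',\qquad r'=r(t,x'),$$

and the same integral for the barred solution. Let $R=\langle r\rangle$.

On $\{r'>R/2\}$ we have $\rho\lesssim\langle r'\rangle^{-1/2}\lesssim R^{-1/2}$. So both $D(r)+D(r')$ and $\rho\,(D(r)+D(r'))$ are $O(g(r))$. The three ranges
$$|x-x'|\le\theta^2,\qquad\theta^2<|x-x'|\le1,\qquad|x-x'|>1$$
contribute $O(\ell^{-1/2}\theta^2)$, $O(\Lambda\theta g(r))$ and $O(\theta g(r))$, respectively.

Now consider $\{r'\le R/2\}$. If $r\le\ell$, it contributes $O(\ell^{1/2})=O(\theta/\ell)$ by (2.5). If $r>\ell$, then $|x-x'|\ge R/2$, and the contribution is

$$\lesssim\theta R^{-3}\int_0^Rs^{-1/2}\big(s^{-1/2}+\beta R^{1/2}\big)s^2\,ds\lesssim\theta g(r).$$

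This proves (4.3).

**Step 2: the recoil of a charge.** Let $\ell\le R\le a$, and let $I\subset[0,t_*]$ be an interval with $|I|\lesssim R^{3/2}$. We claim that

$$\Big|\int_I\delta\dot\eta_j\,dt\Big|\lesssim\Lambda\theta g(R)R^{3/2}.\tag{4.4}$$

The gain over (4.3) is that $g(R)$ replaces $g(0)$.

With $Y_j=X-\xi_j$, we have

$$\delta\dot\eta_j=\frac{q_j}{m_j}\int\delta\big(K(Y_j)\big)f_0\,dz+O(u_c).$$

The last term is acceptable. Choose a constant $\kappa_1$ such that $\kappa_1R\ge\kappa\ell$ on $I$. Let $\mathcal S$ be the set of labels with $\min_I|Y_j|\le\kappa_1R$.

Outside $\mathcal S$ we have $|Y_j|\approx|\bar Y_j|$, so $|\delta(K(Y_j))|\lesssim\theta D(r)|Y_j|^{-3}$. At each time, the integral of this over the labels outside $\mathcal S$ is $O(\Lambda\theta g(R))$. Indeed, $\rho D(r)\lesssim g(R)$ for $R\le|x-\xi_j|\le d$, and $\int\rho\,g(r)\,dx\lesssim\beta$.

For labels in $\mathcal S$ we have $r,\bar r\lesssim R$ on $I$, because $r^{3/2}$ is uniformly Lipschitz in time near a charge. For these labels we use the equation of motion and (4.3):

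$$q_j\int_I\delta\big(K(Y_j)\big)dt=-\big[\delta V\big]_{\partial I}+\int_IO\big(\Lambda\theta g(r)\big)dt .$$

After integration over $\mathcal S$, the last term is $O(\Lambda\theta\beta|I|)$.

At either endpoint of $I$, (4.1) gives $|\delta V|\lesssim\theta g(r)/r$ if $r>\kappa\ell$. Otherwise $r,\bar r\lesssim\ell$ and $|\delta V|\lesssim r^{-1/2}+\bar r^{-1/2}$. The density bounds and $\ell^2=\theta\ell^{1/2}$ give

$$\int_{\mathcal S}|\delta V|f_0\,dz\lesssim\ell^2+\theta\int_0^{O(R)}(s^{-1}+\beta)s^{1/2}ds\lesssim\theta g(R)R^{3/2}.$$

This proves (4.4).

Take $R=a$ and sum (4.4) over consecutive intervals of length $1/\Lambda$. The sum is geometric, so $|\delta\eta_j|\lesssim\beta\theta$ and $|\delta\xi_j|\lesssim\beta\theta/\Lambda$. Thus

$$u_c\lesssim\Lambda^{-1/6}\theta a^{-1/2},$$

which improves the second bound in (4.1).

**Step 3: away from the charges.** Fix a close pair and let $u_a=|\delta X|+a^{3/2}|\delta V|$. On an interval where $r\ge a$, we have $\bar r\ge a/2$ and $u\le u_a\le Cu$. By (4.3),

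$$|\delta\dot V|\le Ca^{-3}(|\delta X|+u_c)+O(\Lambda\beta\theta).$$

Since $a^{-3/2}=\Lambda$ and $\beta=\Lambda^{-1/6}\Lambda a^{-1/2}$, for large $\Lambda$ we get

$$\dot u_a\le C_1\Lambda\big(u_a+\theta a^{-1/2}\big).$$

Choose $M=2C_1$. Then $(u_a/\theta)'\le C_1\Lambda(a^{-1/2}-u_a/\theta)$. If the interval starts at $t'$, it follows that

$$\frac{u_a(t)}{\theta(t)}\le\max\Big(a^{-1/2},\frac{u_a(t')}{\theta(t')}\Big).\tag{4.5}$$

If $r(0)>a$, closeness gives $u_a(0)\le\theta(0)$. So $u_a\le\theta a^{-1/2}$ until $r$ first reaches $a$.

**Step 4: the close passage.** By §3.2, the set $\{t\le t_*:r\le a\}$ is empty or is a single interval $J=[t_1,t_2]$. Consider the second case. By (3.3), $|J|\le C/\Lambda$. At time $t_1$,

$$|\delta Z_k|\le C\theta a^{k-3/2},\qquad|\delta Y|\le C\theta a^{-1/2}.\tag{4.6}$$

This follows from Step 3 and (3.7) if $t_1>0$, and from closeness if $t_1=0$.

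Let $\ell_*=\kappa\max_J\ell$. Split $J$ into the *central interval* $\{r\le\ell_*\}$ and $O(\Lambda)$ *dyadic intervals* on which $r\approx\bar r\approx R$. There are at most two of the latter for each $R=2^{-n}a\ge\ell_*$. By (3.3), a dyadic interval has length $O(R^{3/2})$. The central interval has length $O(\theta)$, and on it $r,\bar r\lesssim\ell$.

Write $\delta F=F(t,Y)-\bar F(t,\bar Y)$. On every subinterval $I$ of a dyadic interval, (4.3) and (4.4) give

$$\Big|\int_I\delta F\,dt\Big|\lesssim\Lambda\theta g(R)R^{3/2}.$$

By (3.5), the supremum and the total variation of $\bar B_k$ on $I$ are $O(R^{k+1/2})$. Integrating by parts gives the first bound below. The second follows from (3.7) and (4.1):

$$\Big|\int_I\bar B_k\,\delta F\,dt\Big|\lesssim\Lambda\theta g(R)R^{k+2},\qquad|\delta B_k|\lesssim\theta g(R)R^k.\tag{4.7}$$

*The elements $A,L,\tau$.* Here $k\ge0$, and $\delta\dot Z_k=\bar B_k\,\delta F+(\delta B_k)F$. The increment of $\delta Z_k$ on $I$ is therefore
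$$O\big(\theta g(R)(\Lambda R^{k+2}+R^{k+3/2})\big).$$
On the central interval, (3.5) bounds the increment by $O(\theta\ell^{k+1/2})$. The dyadic sum is geometric, so the total is
$$O(\Lambda\beta\theta a^{k+2})=O(\Lambda^{-1/6}\theta a^{k-3/2}).$$
Together with (4.6), this gives

$$|\delta Z_k|\le C\theta a^{k-3/2}\quad\text{on }J,\qquad k\ge0.\tag{4.8}$$

*The energy.* Let $t_0$ minimize $r$ on $J$, and put $F_0=F(t_0,0)$. By (3.2) and (3.3), $|F(t,Y)-F_0|\lesssim r^{1/2}$ on $J$. Using the same constant vector $F_0$ for both solutions, we have

$$\frac d{dt}(\delta h-F_0\cdot\delta Y)=\bar W\cdot\delta F+\delta W\cdot(F-F_0).$$

Since $B_{-1}=W$, (4.7) bounds the increment on $I$ by $O(\Lambda\theta g(R)R)=O(\Lambda\theta(1+\beta R))$.

On the central interval, (4.3) gives $|\delta F|\lesssim\Lambda\theta/\ell=\Lambda\ell^{1/2}$. There, (3.3) also gives $\int(|W|+|\bar W|)\,dt\lesssim\theta^{2/3}=\ell$. So the increment on the central interval is $O(\Lambda\theta)$.

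The total increment is $O(\Lambda^2\theta)$. Since $\Lambda/\beta\to0$ and $a^{-5/2}\le\Lambda^2$, we obtain

$$|\delta h|\le\Lambda\beta\theta+C|\delta Y|\quad\text{on }J.\tag{4.9}$$

*Return to position and velocity.* Insert (4.8) and (4.9) in (3.6), and put $s=r^+\le2a$. Absorb the term $Cs^2|\delta Y|$ and use $\Lambda s^{3/2}\le C$. This gives

$$|\delta Y|+(r^-)^{3/2}|\delta W|\le C\theta\big(s^{-1/2}+\beta s^{1/2}\big).\tag{4.10}$$

If $s\le\ell$, we use instead the trivial bound $Cs\le C\theta\ell^{-1/2}$ for the left side. If $s>\ell$, then $s\ge\langle r^-\rangle$, and by (4.2) either $s\le2\langle r^-\rangle$ or $\beta s^{1/2}\le1$. In every case the left side of (4.10) is at most $C\theta D(r^-)$. Adding $u_c$, we get $u\le C\theta D(r^-)$ on $J$.

**Step 5: conclusion.** There is no further passage after $t_2$, so (4.5) applies up to $t_*$. Altogether,
$$u\le C_2\theta D(r^-)\quad\text{on }[0,t_*].$$
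Choose $\Gamma=2C_2$. This improves the first bound in (4.1).

The improved bounds hold at $t=0$. Indeed, $u_c(0)=0$, while (4.2) follows directly from closeness, as do (4.8) and (4.9) when $r(0)\le a$.

For fixed $\Lambda$, the functions $u/(\theta D(r^-))$ are equicontinuous in time over all close pairs. To see this, note that positions are uniformly Hölder, velocities are uniformly Lipschitz where $r^-$ is bounded below, and the velocity term in $u$ is at most $Cr^-$. A continuity argument therefore proves (4.1) on $[0,T_1]$.

Finally, (4.1), (4.8) and (4.9) bound the quantity in the proposition by $O(\Lambda^C\theta+\ell)$. For large $\Lambda$ this is at most $e^{-\Lambda/4}$. ∎

**Proof of (b).** Apply Proposition 5 to characteristics with the same initial point, and let $\Lambda\to\infty$. The charges and $f_0$-almost all characteristics agree on $[0,T_1]$. By Lemma 3, $f=\bar f$ there. Iterate. The remaining assertions are in Lemma 3. ∎

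## 5. Classical regularity

We now prove (c). Take $H$ at least twice the bound for $|h|$ on $\{f>0\}$.

### 5.1. Hölder continuity

Apply Proposition 5 with the two solutions equal. It can be started at any time and, by reversibility, run in either direction. After finitely many iterations we obtain $\alpha\in(0,1/2)$ such that, for any two $H$-characteristics,

$$|\delta\mathcal Z_t|\lesssim|\delta\mathcal Z_{t'}|^\alpha\qquad\text{whenever }t,t'\in[0,T]\text{ and }|\delta\mathcal Z_{t'}|\le1.\tag{5.1}$$

Collision-free states are dense, and $H$ can be taken arbitrarily large. So the flow extends by continuity to all states with $r>0$. The extended trajectories solve the characteristic equations off the charges. They inherit (3.3), so they have finitely many collisions in $[0,T]$.

The datum $f_0$ is a Lipschitz function of $\mathcal Z_0$. Combine this with (5.1) and the Hölder continuity of $\mathcal Z_t$ along trajectories. After decreasing $\alpha$, we get, for states with $|h|\le H$,

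$$|f(t,z)-f(t',z')|\lesssim\big(|t-t'|+|\mathcal Z_t(z)-\mathcal Z_{t'}(z')|\big)^\alpha.\tag{5.2}$$

In particular, $\rho$ is locally Hölder off the charges. By interior Schauder estimates, $\nabla_xE$ is continuous there. Hence the flow is $C^1$ along collision-free arcs.

### 5.2. Improved bounds on the force

Near a charge, put $\hat\rho(t,y)=\rho(t,\xi(t)+y)$ and $r=|y|$. For small $r$ and $|y-y'|\le r/2$,

$$
\begin{aligned}
|\hat\rho(t,y)-\hat\rho(t',y)|&\lesssim r^{-1/2}|t-t'|^\alpha,\\
|\hat\rho(t,y)-\hat\rho(t,y')|&\lesssim r^{-1/2}\big(|y-y'|/r\big)^\alpha.
\end{aligned}\tag{5.3}
$$

For the first bound, apply (5.2) at equal relative coordinates $(y,w)$. Then integrate over the shell $|h|\le H$, which has volume $O(r^{-1/2})$.

For the second, write $y'=cOy$ with $O$ a rotation and $|c-1|+|O-I|\lesssim|y-y'|/r$. Substitute $w'=c^{-1/2}Ow$. The elements $Z$ are bounded, homogeneous and equivariant under rotations, so they change by $O(|y-y'|/r)$. The Jacobian is $c^{-3/2}$, and (5.2) applies again.

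Let $|y|\le R$ and $|t-t'|\lesssim R^{3/2}$. Use the splitting of §3.1 with $s=R^{1-\alpha}$. By (5.3), (2.5) and (3.1),

$$|F(t,y)-F(t',y)|\lesssim s^{1/2}R^{3\alpha/2}+R^{3/2}/s\lesssim R^{1/2+\alpha}.$$

The field $F(t,\cdot)$ is a gradient, with divergence $4\pi\gamma\hat\rho$. By (3.2), (5.3) and Schauder estimates on balls of radius comparable to $r$,
$$|\nabla F(t,y)|\lesssim r^{-1/2},\qquad[\nabla F(t,\cdot)]_{C^\alpha(B(y,r/8))}\lesssim r^{-1/2-\alpha}.$$

Interpolate these bounds with the preceding one. With $\nu=\alpha^2/(1+\alpha)$ and $|t-t'|\lesssim r^{3/2}$, we obtain

$$|F(t,y)-F(t',y)|+r|\nabla F(t,y)-\nabla F(t',y)|\lesssim r^{1/2+\nu}.\tag{5.4}$$

### 5.3. The flow is $C^1$ across a collision

Consider an extended trajectory with a collision, and times $t_-<t_+$ close to it on either side. Let $\mathcal U$ be a small ball around its state at $t_-$. We choose these so that every trajectory from $\mathcal U$ stays near the charge on $[t_-,t_+]$ and attains its minimum distance at an interior time $t_0$.

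Let $\Phi$ be the continuous map from $\mathcal U$ to the states at time $t_+$. Let $\mathcal N\subset\mathcal U$ be the relatively closed null set of states that collide during $[t_-,t_+]$. We show that $\Phi\in C^1(\mathcal U)$.

**The derivative extends continuously to $\mathcal N$.** For $z\notin\mathcal N$, let primes denote derivatives with respect to $z$ in a fixed unit direction. Set

$$\zeta=\big(h'-F(t_0,Y)\cdot Y',\ A',\ L',\ \tau'\big).$$

The infinitesimal form of (3.6), after absorbing $r^2|Y'|$, gives
$$|Y'|+r^{3/2}|W'|\lesssim r^{-1/2}|\zeta|.$$
Differentiating (3.5) then shows that the last three components of $\dot\zeta$ are $O(r^{-1}|\zeta|)$. Since $\nabla F$ is symmetric, the first component of $\dot\zeta$ equals

$$W'\cdot\big(F(t,Y)-F(t_0,Y)\big)+W\cdot\big(\nabla F(t,Y)-\nabla F(t_0,Y)\big)Y'.$$

By (5.4) and (3.3),

$$|\dot\zeta|\lesssim r^{-3/2+\nu}|\zeta|\lesssim|t-t_0|^{-1+2\nu/3}|\zeta|.\tag{5.5}$$

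The coefficient is uniformly integrable. Thus the functions $\zeta$ are uniformly bounded and equicontinuous in time.

Let $z_n\notin\mathcal N$ converge to $z_\circ\in\mathcal N$, whose collision time is $t_\circ$. By (3.3), $t_0(z_n)\to t_\circ$. By Arzelà–Ascoli, the variations have subsequential limits. Each limit solves the variational equation along the limiting trajectory for $t\ne t_\circ$, has the prescribed value at $t_-$, and has continuous $\zeta$.

The difference of two such limits satisfies (5.5), so it vanishes by Gronwall's lemma. Hence the limit is unique, and $\nabla\Phi$ extends continuously to $\mathcal U$.

**The set $\mathcal N$ is removable.** Work in a compact part of $\mathcal U$. Let $z$ be at a small distance $s>0$ from $\mathcal N$, and let $z_\circ\in\mathcal N$ be a nearest point, with collision time $t_\circ$.

On the open segment from $z$ to $z_\circ$, the functions $L(t_\circ)$ and $\tau(t_\circ)$ have bounded derivatives. By (3.4), they tend to zero at $z_\circ$. So for the trajectory of $z$,

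$$|L(t_\circ)|+|\tau(t_\circ)|\lesssim s.$$

By (3.4) and (3.3), $r(t_\circ)\lesssim s^{2/3}$ and $|t_0-t_\circ|\lesssim s$. Since $\dot L=Y\times F$ is bounded, $|L(t_0)|\lesssim s$. As $\sigma(t_0)=0$, (3.4) now gives $r(t_0)\lesssim s^2$.

By Lemma 3(2), the $s$-neighbourhood of $\mathcal N$ therefore has measure $O(s^2)$, locally. It follows that the projection of $\mathcal N$ on each coordinate hyperplane is null. So almost every line parallel to a coordinate axis misses $\mathcal N$. The distributional gradient of $\Phi$ is thus the continuous extension found above, and $\Phi\in C^1(\mathcal U)$.

### 5.4. Proof of (c)

Fix $(t,z)$ with $r>0$, and follow its extended trajectory back to time $0$. If it is at a charge at time $0$, then $f$ vanishes near $(t,z)$, by continuity of the flow and the support assumption on $f_0$.

Otherwise, near $(t,z)$, the backward flow is a finite composition of collision-free flows and time-reversed maps of the kind treated in §5.3. Each of these is $C^1$. Since $f$ is the composition of $f_0$ with this flow, it is $C^1$ near $(t,z)$.

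The assertions on $\xi_j$ and $\nabla_xE$ were proved in §3 and §5.1. This completes the proof of the theorem. ∎
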